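\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\sm}{\setminus}

\begin{document}


\title{Residual finiteness of virtual braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the virtual braid group $VB_n$ is residually finite for
every $n$. The same holds for every Artin group whose irreducible
standard parabolic subgroups free of infinity are of type $A$, $B$, $I_2$
or $\widetilde A$, and in particular for every Artin group with
triangle-free defining graph. We embed all these groups into mapping class
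groups and obtain their finite quotients from quantum representations.
\end{abstract}

\maketitle

\section{Introduction and statements}

Let $VB_n$ be the virtual braid group on $n$ strands (see \cite{Ka}).
It has generators $\sigma_i,\tau_i$, for $1\leq i<n$. The $\sigma_i$
satisfy the braid relations, the $\tau_i$ satisfy the Coxeter relations of
the symmetric group $\mathfrak S_n$, and
\[ \sigma_i\tau_j=\tau_j\sigma_i \quad (|i-j|\geq 2),\qquad
\tau_i\tau_j\sigma_i=\sigma_j\tau_i\tau_j \quad (|i-j|=1). \]
For a compact oriented surface $F$ we write $\Mod(F)$ for the mapping class
group relative to the boundary, $T_c$ for the Dehn twist along a curve $c$,
and $i(c,c')$ for the geometric intersection number.

Our first result settles the residual finiteness problem for virtual braids.

\begin{proposition}\label{vb}
The group $VB_n$ is residually finite for every $n$. Moreover, it embeds
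into the mapping class group of a closed surface, and into the automorphism
group of a finitely generated free group.
\end{proposition}

\begin{remark}
Residual finiteness was known for $n\leq 3$ (see \cite{BMVW}), and to our
knowledge it was open for every $n\geq 4$. The usual proof for classical
braids relies on Artin's action on a free group. It breaks down here, since
Chterental (\cite{Ch}) showed that the natural extension
$VB_n\to {\rm Aut}(\mathbb F_{n+1})$ of this action is not injective for
$n\geq 4$.
\end{remark}

Our final deduction resembles the one used by Funar in \cite{F} for central extensions of
mapping class groups. One places the group inside another one having an
asymptotically faithful sequence of quantum representations, and applies
Malcev's theorem to each image. The new step is the construction of the
embedding, which works for a large class of Artin groups.

Let $S$ be a finite set with labels $m_{uv}=m_{vu}\in\{2,3,\ldots,\infty\}$,
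for $u\neq v$. The Artin group $A=A(S)$ is generated by $S$, subject to
$uvu\cdots=vuv\cdots$, with $m_{uv}$ letters on each side, whenever
$m_{uv}<\infty$. For $Y\subset S$ let $A_Y$ be the standard parabolic
subgroup generated by $Y$. By \cite{vdL} we have $A_Y=A(Y)$ and
$A_Y\cap A_{Y'}=A_{Y\cap Y'}$. We call $Y$ {\em complete}, or free of
infinity, if all its labels are finite. It is {\em irreducible} if its
Coxeter graph, whose edges are the pairs with label at least $3$, is
connected.

\begin{definition}
The Artin group $A$ is of {\em planar type} if every complete irreducible
subset of $S$ is of type $A_r$, $B_r$, $I_2(m)$ or $\widetilde A_r$
$(r\geq 2)$.
\end{definition}

The defining graph of $A$ has an edge for each pair with finite label.
If this graph has no triangle then $A$ is of planar type, whatever the
labels are. These are the Artin groups of FC type and dimension at most two.

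\begin{proposition}\label{emb}
Let $A$ be of planar type. There are a compact connected surface $F$ with
non-empty boundary, a homomorphism $\varphi:A\to\Mod(F)$ and disjoint
non-separating curves $c_u\subset F$, for $u\in S$, such that for all
$g\in A$ and $u,v\in S$
\[ i(\varphi(g)c_u,c_v)=0 \quad\Longleftrightarrow\quad
g\in A_{S\sm v}\,A_{S\sm u}. \]
In particular $\varphi$ is injective. It sends generators to products of
disjoint Dehn twists, and to single Dehn twists if all labels lie in
$\{2,3,\infty\}$.
\end{proposition}

\begin{corollary}\label{rf}
Artin groups of planar type are residually finite. Their standard parabolic
subgroups and the double cosets $A_{S\sm v}A_{S\sm u}$ are closed in the
profinite topology. This holds in particular for every Artin group with
triangle-free defining graph.
\end{corollary}

Artin groups of spherical type are linear (\cite{CW,Di}), and hence
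residually finite. Residual finiteness was also proved for even Artin groups
of FC type in \cite{BMP}, for forests and some other graphs in \cite{BJP},
and for most triangles of large type and further two-dimensional examples
in \cite{J}. Corollary \ref{rf} needs no assumption on the parity or the
size of the labels of a triangle-free graph, nor on its cycles. It does not
contain all these earlier results, as we do not treat complete subsets of
type $D$, $E$, $F$, $H$ or triangles of hyperbolic type. Some restriction
is necessary in Proposition \ref{emb}, since Wajnryb (\cite{W}) proved that
$A(E_6)$ has no embedding sending the generators to Dehn twists.

Several ingredients are borrowed. The plumbing of annuli comes from
\cite{PV,CP}, and the folding which deals with labels $m\geq 4$ from
\cite{Cr,CP}. Ping-pong with subsurface projections was used in \cite{CLM}
to embed right-angled Artin groups (see also \cite{Ko}). Those embeddings
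use high powers of mapping classes, and powers do not satisfy braid
relations. We conjugate the generators by high powers of auxiliary twists
instead, and run the induction on double cosets.

\section{Proof of Proposition \ref{vb} and Corollary \ref{rf}}

In this section we assume Proposition \ref{emb}. If $g\in A$ is non-trivial
then $g\notin A_{S\sm u}$ for some $u$, and so
\begin{equation}\label{moves}
i(\varphi(g)c_u,c_u)\neq 0 .
\end{equation}
Let $\Sigma_0$ be the closed surface obtained by gluing to $F$ a connected
surface of genus $2$ with the same number of boundary components. Its genus
is at least $3$. Curves in $F$ have the same intersection numbers in $F$ and
in $\Sigma_0$, so (\ref{moves}) shows that $A$ embeds into $\Mod(\Sigma_0)$.

Let $\Sigma$ be a closed surface of genus at least $3$. Andersen (\cite{A})
and Freedman, Walker and Wang (\cite{FWW}) proved that the $SU(2)$ quantum
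representations $\rho_k:\Mod(\Sigma)\to PU(N_k)$ are asymptotically
faithful, which means that their kernels have trivial intersection. The image
of $\rho_k$ is a finitely generated linear group, hence residually finite by
Malcev's theorem. Thus, as in \cite{FWW,F}, every non-trivial element of
$\Mod(\Sigma)$ survives in a finite quotient of the image of some $\rho_k$.
With $\Sigma=\Sigma_0$ this shows that $A$ is residually finite.

Consider next the word
\[ w(g)=[\varphi(g)T_{c_u}\varphi(g)^{-1},\,T_{c_v}]\in\Mod(\Sigma_0). \]
Two Dehn twists commute exactly when their curves have intersection number
zero (\cite{FM}, Chapter 3). Hence $w(g)=1$ if and only if
$g\in A_{S\sm v}A_{S\sm u}$. If $g$ is outside this double coset, choose a
finite quotient of $\Mod(\Sigma_0)$ in which $w(g)$ survives. There the image
of $g$ differs from the image of any element of the double coset, which is
therefore closed. For $u=v$ we find that $A_{S\sm u}$ is closed, and then so
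is $A_Y=\bigcap_{u\notin Y}A_{S\sm u}$. This proves Corollary \ref{rf}.

Let $KB_n$ be the kernel of the homomorphism $VB_n\to\mathfrak S_n$ which
sends $\sigma_i$ to $1$ and $\tau_i$ to $(i,i+1)$. By a theorem of Rabenda
(see \cite{BB,BCP}), $KB_n$ has generators $\delta_{ij}$, for
$1\leq i\neq j\leq n$, and defining relations
\[ \delta_{ij}\delta_{kl}=\delta_{kl}\delta_{ij},\qquad
\delta_{ij}\delta_{jk}\delta_{ij}=\delta_{jk}\delta_{ij}\delta_{jk}, \]
where different letters denote different indices. So $KB_n$ is an Artin group.

View $\delta_{ij}$ as an arrow from $i$ to $j$. Two arrows have label $\infty$
exactly when they have the same source, have the same target, or are
opposite. A complete set of arrows is thus a disjoint union of directed paths
and of directed cycles of length at least $3$. A path with $r$ arrows has type
$A_r$ and a cycle with $r$ arrows has type $\widetilde A_{r-1}$. Therefore
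$KB_n$ is of planar type. We apply Proposition \ref{emb} to it.

As an extension of $\mathfrak S_n$ by $KB_n$, the group $VB_n$ embeds into
the wreath product $G=(KB_n)^{n!}\rtimes\mathfrak S_n$. Using the two handles
outside $F$, choose a surjection $\pi_1(\Sigma_0)\to\mathfrak S_n$ which is
trivial on $\pi_1(F)$. The corresponding cover $\Sigma$ contains $n!$ disjoint
copies of $F$, freely permuted by $\mathfrak S_n$. We obtain a homomorphism
$G\to\Mod(\Sigma)$.

This homomorphism is injective. Each copy of $c_u$ meets once some curve in
the same copy of $F$, so different copies of $c_u$ are not isotopic. Hence the
kernel lies in $(KB_n)^{n!}$, and then it is trivial by (\ref{moves}). The
quantum representations of $\Mod(\Sigma)$ now restrict to an asymptotically
faithful sequence of representations of $VB_n$, and $VB_n$ is residually
finite.

Finally, (\ref{moves}) shows that $KB_n$ acts faithfully on the free group
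$\pi_1(F)$, based at a boundary point. So $G$ acts faithfully on the free
product of $n!$ copies of $\pi_1(F)$. This proves Proposition \ref{vb}.

\begin{remark}
Once the embeddings are known, one could also quote Grossman's theorem
(\cite{Gr}) that mapping class groups are residually finite. The argument
above shows in addition that the elements of $VB_n$ are separated by the
finite dimensional unitary representations ${\rm Ad}\circ\rho_k$. It does not
decide whether $VB_n$ is linear.
\end{remark}

\section{Proof of Proposition \ref{emb}}

We first replace the labels by a graph. Let $N$ be a common multiple of the
numbers $m-1$, where $m$ runs over the finite labels $m\geq 4$. Take $N=1$ if
there are none. The graph $\widehat\Gamma$ has vertex set
$S\times\{1,\ldots,N\}$, and we say that $(u,i)$ lies {\em over} $u$. Its edges
are as follows.
\begin{itemize}
\item If $m_{uv}=3$, join $(u,i)$ to $(v,i)$ for every $i$.
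\item If $4\leq m_{uv}<\infty$, divide $\{1,\ldots,N\}$ into intervals of
$m_{uv}-1$ consecutive integers. Join $(u,i)$ to $(v,j)$ when $i$ and $j$ are
in the same interval and $|i-j|=1$.
\end{itemize}
In both cases the subgraph over $\{u,v\}$ is a disjoint union of paths with
$m_{uv}-1$ vertices.

For each vertex $z$ of $\widehat\Gamma$ take an oriented annulus $R_z$ with core
$\gamma_z$. Choose disjoint squares running across $R_z$, one for each neighbor
of $z$ and two spare ones. The components of the complement of the squares in
$R_z$ are its {\em gaps}. For each edge of $\widehat\Gamma$ plumb the two annuli
along the corresponding squares, and call the resulting oriented surface $F_0$.
Then $\gamma_z$ and $\gamma_{z'}$ meet once if $z$ and $z'$ are adjacent, and are
disjoint otherwise.

Let $E$ be the set of those subsets of $S$ which are singletons or pairs with
label $\infty$. For each $e\in E$, each $z$ over an element of $e$ and each gap of
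$R_z$, draw in this gap an arc across $R_z$. We take all these arcs disjoint.
Order cyclically the arcs belonging to $e$, and attach to $F_0$ a band from the
end of each arc to the beginning of the next. The arcs and the cores of the bands
form a simple closed curve $c_e$. Plumb a further annulus, with core $x_e$,
across one of these bands. Finally attach more bands, to obtain a connected
oriented surface $F$ of genus at least $2$. By construction:
\begin{itemize}
\item the curves $c_e$ are pairwise disjoint, and $c_e$ meets $R_z$ only when
$z$ lies over an element of $e$;
\item $x_e$ meets $c_e$ once, and is disjoint from $F_0$ and from $c_f$ for
$f\neq e$.
\end{itemize}
We put $c_u=c_{\{u\}}$.

Choose an element $s(e)$ in each pair $e\in E$, and fix an integer $M>0$. For
$u\in S$ set
\[ \theta(u)=\prod_{i=1}^N T_{\gamma_{(u,i)}},\qquad
\psi_u=\prod_{s(e)=u}T_{c_e}^M,\qquad
\varphi(u)=\psi_u\,\theta(u)\,\psi_u^{-1}. \]

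\begin{lemma}\label{hom}
Both $\theta$ and $\varphi$ extend to homomorphisms $A\to\Mod(F)$. The group
$\varphi(A_{S\sm e})$ fixes $c_e$. If $Y$ is complete, the restrictions of
$\varphi$ and $\theta$ to $A_Y$ are conjugate by a mapping class fixing all the
curves $c_e$.
\end{lemma}
\begin{proof}
Consider an irreducible Artin group of spherical type with Coxeter number $m$.
Let $a$ and $b$ be the products of the generators in the two classes of the
bipartition of its Coxeter graph. By \cite{BS} its Garside element is
\begin{equation}\label{delta}
\Delta=aba\cdots=bab\cdots \qquad (m \text{ factors}).
\end{equation}
Type $A_{m-1}$ has Coxeter number $m$. Applying (\ref{delta}) to each path over
$\{u,v\}$, we see that $\theta(u)$ and $\theta(v)$ satisfy their Artin relation
when $3\leq m_{uv}<\infty$. They commute when $m_{uv}=2$. Thus $\theta$ is a
homomorphism.

The $\psi_u$ commute with each other and fix every $c_e$. If $m_{uv}<\infty$ then
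no pair of $E$ containing $v$ contains $u$, so $\psi_v$ commutes with $\theta(u)$.
Hence, for $Y$ complete and $\psi_Y=\prod_{v\in Y}\psi_v$, we have
$\varphi(u)=\psi_Y\theta(u)\psi_Y^{-1}$ for all $u\in Y$. Every relation of $A$
involves a complete pair, so $\varphi$ is a homomorphism. Finally $\theta(u)$, and
hence $\varphi(u)$, fixes $c_e$ when $u\notin e$.
\end{proof}

The statement suited to induction is the following.

\begin{proposition}\label{key}
If $M$ is large enough then the following holds. Let $Y\subset S$, and let
$e,f\in E$ each contain at most one element of $Y$. If $g\in A_Y$ satisfies
$i(\varphi(g)c_e,c_f)=0$, then $g\in A_{Y\sm f}\,A_{Y\sm e}$.
\end{proposition}

We allow $e=f$. We treat complete subsets first, in three lemmas.

Let $Z$ be a path or a cycle, viewed as a Coxeter graph of type $A$ or
$\widetilde A$. Let $P$ be the disk or annulus obtained by thickening a path or
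cycle whose {\em edges} are the elements of $Z$, with the vertices as marked
points. Each $z\in Z$ gives a band of $P$. We write $\delta_z$ for its cocore, and
$\delta_X=\bigcup_{z\in X}\delta_z$ for $X\subset Z$. Sending $z$ to the half-twist
along the core of its band embeds $A(Z)$ into the mapping class group of the
marked surface $P$. This is Artin's theorem for a path, and is proved in \cite{KP}
for a cycle. Isotopies in $P$ are relative to the boundary and to the marked
points.

\begin{lemma}\label{planar}
Let $U,V\subset Z$ be non-empty and $h\in A(Z)$. If $h(\delta_U)$ can be isotoped
so as to have no interior point in common with $\delta_V$, then
$h\in A(Z\sm V)\,A(Z\sm U)$.
\end{lemma}
\begin{proof}
If $X\neq\emptyset$, the arcs $\delta_X$ cut $P$ into disks. The stabilizer of
$\delta_X$ in the mapping class group of $P$ is the product of the braid groups of
these disks, which is $A(Z\sm X)$.

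Let $\widetilde P$ be the universal cover of $P$, a disk or a strip, and number its
marked points consecutively. Each half-twist, and hence $h$, has a lift which is
the identity on the boundary. Let $\delta$ be the lift of some $\delta_z$, separating
the points $k$ and $k+1$. The set of marked points to the left of the image of
$\delta$ is obtained from $\{j\leq k\}$ by removing finitely many points and adding
equally many. Indeed this holds for the generators and is preserved under
composition.

Consequently the number of marked points between two lifts of arcs of
$\delta_V\cup h(\delta_U)$ is the same as the number between the corresponding
lifts of arcs of $\delta_V\cup\delta_U$. In particular, for $z\in U\cap V$ there is no
marked point between $h(\delta_z)$ and $\delta_z$, and we can assume that these two
arcs coincide. The two systems then cut $P$ into corresponding disks containing
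equal numbers of marked points. Hence some mapping class $h_1$ fixes $\delta_V$ and
sends $\delta_U$ to $h(\delta_U)$. We get $h_1\in A(Z\sm V)$ and
$h_1^{-1}h\in A(Z\sm U)$.
\end{proof}

Now let $Y\subset S$ be complete and irreducible. We choose a connected component
$Z$ of the subgraph of $\widehat\Gamma$ over $Y$, as follows.
\begin{itemize}
\item If all labels of $Y$ are $2$ or $3$, so that $Y$ has type $A_r$ or
$\widetilde A_r$, take $Z=Y\times\{1\}$.
\item If $Y$ has type $I_2(m)$ with $m\geq 4$, take any component. It is a path
with $m-1$ vertices.
\item If $Y$ has type $B_r$ with $r\geq 3$, let $v_1,v_2$ be the pair with label
$4$, where $v_1$ is the end vertex. Take the component containing the path
$(v_2,1),(v_1,2),(v_2,3)$. It is a path with $2r-1$ vertices.
\end{itemize}
For $X\subset Y$ let $\widehat X$ be the set of vertices of $Z$ over $X$. By
(\ref{delta}), sending $u\in Y$ to the product of the elements of $\widehat u$
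defines a homomorphism $\iota:A_Y\to A(Z)$.

\begin{lemma}\label{lift}
Let $g\in A_Y$, $u\in e\cap Y$ and $v\in f\cap Y$, where $e,f\in E$. If
$i(\theta(g)c_e,c_f)=0$, then $\iota(g)(\delta_{\widehat u})$ can be isotoped so as to
have no interior point in common with $\delta_{\widehat v}$.
\end{lemma}
\begin{proof}
Let $F_Z$ be the union of the annuli $R_z$, for $z\in Z$. In each of them select two
squares, namely those shared with its neighbors in $Z$, completed by spare ones if
necessary. They cut $R_z$ into two rectangles. We call {\em long sides} the sides of
these rectangles lying on $\partial F_Z$. Each rectangle contains a gap.

The surface $F_Z$ has an involution which is a half-turn on each selected square
and exchanges the two rectangles of each annulus. The quotient is $P$, and the marked
points are the branch points. The preimage of $\delta_z$ consists of one arc across
each of the two rectangles of $R_z$. The twist $T_{\gamma_z}$ is a lift of the
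half-twist $z$ (see \cite{FM}, Section 9.4). The annuli of the other components over
$Y$ are disjoint from $F_Z$. So $\theta(g)$ preserves $F_Z$, and restricts there to the
lift of $h=\iota(g)$ which is the identity on the boundary.

Put $h(\delta_{\widehat u})$ in minimal position with respect to $\delta_{\widehat v}$,
and suppose that an interior intersection point remains. Lift both systems to the
universal cover $\widetilde F_Z$ of $F_Z$. We find arcs $\alpha$ and $\beta$, one from
each system, which cross at an interior point.

We claim that $\alpha$ and $\beta$ have no other common point, not even an endpoint.
Otherwise they bound a bigon with at most one corner on the boundary, and inside it
there is an innermost one. A deck transformation of $\widetilde F_Z\to P$ preserving
this innermost bigon preserves each of its sides, as they belong to different systems.
It then fixes the corners and so is trivial. Thus the bigon projects to a bigon of $P$
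without marked points, contradicting minimality. This proves the claim.

The four endpoints of $\alpha$ and $\beta$ are therefore distinct and alternate along
the boundary. They lie on four different lifts of long sides, since each long side
contains only one point over an endpoint of the arcs $\delta_z$. Every rectangle over
$u$ is crossed by an arc of $c_e$, and every rectangle over $v$ by an arc of $c_f$.
Sliding endpoints within these four sides, we can thus replace $\alpha$ and $\beta$ by
lifts of arcs of $\theta(g)c_e$ and of $c_f$. Their endpoints still alternate.

Now $F_Z$ is cut out of $F$ by disjoint proper arcs, which are ends of bands or sides of
squares. Each of these is crossed at most once by $c_f$. The same is true of
$\theta(g)c_e$, because $\theta(g)$ is the identity on these arcs. In the universal cover
of $F$ their lifts are separating. Hence the lifts of $\theta(g)c_e$ and $c_f$ which
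extend $\alpha$ and $\beta$ leave $\widetilde F_Z$ into four different components of its
complement, and never return. Their ends are linked, and so
$i(\theta(g)c_e,c_f)\neq 0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{fold}
Let $X,X'\subset Y$ and $g\in A_Y$. If $\iota(g)\in A(\widehat X)\,A(\widehat X')$, then
$g\in A_X\,A_{X'}$.
\end{lemma}
\begin{proof}
In types $A$ and $\widetilde A$ the map $\iota$ is an isomorphism respecting parabolic
subgroups. In the other two cases we use the Garside structure (see \cite{BS,Cha}).
A positive element is {\em simple} if it divides $\Delta$. Write $L(w)$ and $R(w)$ for the
sets of generators dividing a positive element $w$ on the left and on the right. If $w$
is simple, then $s\notin L(w)$ if and only if $sw$ is simple, and similarly on the right.
Every element has a unique normal form $\Delta^kw_1\cdots w_l$, where the $w_j$ are
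simple, different from $1$ and $\Delta$, and $L(w_{j+1})\subset R(w_j)$. It is positive if
and only if $k\geq 0$, and then its set $L$ is that of its first factor.

The graphs $Y$ and $Z$ have the same Coxeter number, namely $m$ or $2r$. So
$\iota(\Delta_Y)=\Delta_Z$ by (\ref{delta}), and $\iota$ sends simple elements to simple
elements. Let $w$ be simple. If $s\in L(w)$, then $\widehat s\subset L(\iota(w))$. If
$s\notin L(w)$, then $\iota(s)\iota(w)$ is simple, so $\widehat s$ is disjoint from
$L(\iota(w))$. The same holds for $R$. Therefore $\iota$ preserves normal forms. In
particular $\iota(w)$ is positive only if $w$ is, and
\begin{equation}\label{start}
L(\iota(w))=\widehat{L(w)} \qquad\text{for all positive } w.
\end{equation}
Also $\iota(\Delta_X)=\Delta_{\widehat X}$, as it is a simple element of $A(\widehat X)$
divisible by all its generators.

We can replace $g$ by $\Delta_X^k\,g\,\Delta_{X'}^k$, with $k$ large. Then $\iota(g)=pq$ with
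$p\in A(\widehat X)$ and $q\in A(\widehat X')$ both positive, and so $g$ is positive. Write
$g=g_1g_2$, where $g_1\in A_X$ and $g_2$ are positive and $L(g_2)\cap X=\emptyset$. The least
common multiple of the left divisors $p$ and $\iota(g_1)$ of $\iota(g)$ has the form
$\iota(g_1)p'$, where $p'\in A(\widehat X)$ is a positive left divisor of $\iota(g_2)$. By
(\ref{start}) we have $p'=1$. Thus $p$ divides $\iota(g_1)$ on the left, and $\iota(g_2)$
divides $q$ on the right. The set of letters of a positive word depends only on the element
it represents. Hence $g_2\in A_{X'}$.
\end{proof}

To pass from complete subsets to arbitrary ones we use projections to annuli. Say that two
curves {\em cross} if their intersection number is non-zero. For curves $y,y'$ crossing $c$,
let $d_c(y,y')$ be the distance between their projections to the annular complex of $c$
(\cite{MM}, Section 2.4). It is symmetric, satisfies the triangle inequality, and is
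invariant under $\Mod(F)$. There is a constant $K$, depending only on $F$, such that:
\begin{enumerate}
\item[(a)] $d_c(y,y')\leq K$ if $i(y,y')\leq 1$;
\item[(b)] $d_c(y,T_c^My)\geq M-K$;
\item[(c)] if $c,c',y$ cross pairwise, then $d_c(c',y)\leq K$ or $d_{c'}(c,y)\leq K$.
\end{enumerate}
For (a) and (b) see \cite{MM}. Property (c) is Behrstock's inequality (\cite{Be}, see also
\cite{Ma}). The surface $F$ does not depend on $M$, so we can take $M>5K$. The next lemma is
a standard consequence of (c).

\begin{lemma}\label{chain}
Let $z_0,\ldots,z_k$ be curves, with $k\geq 2$, such that consecutive ones cross and
$d_{z_j}(z_{j-1},z_{j+1})>2K$ for $0<j<k$. Then $z_0$ crosses $z_k$.
\end{lemma}
\begin{proof}
We show by induction, for $0<j<k$, that $z_0$ crosses $z_j$ and $d_{z_j}(z_0,z_{j+1})>K$.
This holds for $j=1$. If it holds for $j$, then $z_0$ crosses $z_{j+1}$ by (a), and
$d_{z_{j+1}}(z_0,z_j)\leq K$ by (c). When $j+1<k$, the triangle inequality gives
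$d_{z_{j+1}}(z_0,z_{j+2})>K$. For $j=k-1$ we obtain the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We argue by induction on the cardinality of $Y$. If $e$ or $f$ is disjoint from $Y$ there is
nothing to prove. So let $e\cap Y=\{u\}$ and $f\cap Y=\{v\}$. By Lemma \ref{hom} neither the
hypothesis nor the conclusion changes when $g$ is replaced by another element of the double
coset $A_{Y\sm v}\,g\,A_{Y\sm u}$.

Suppose first that $Y$ is complete. Then $A_Y$ is the direct product of its irreducible
factors. If $u$ and $v$ lie in different factors then $A_Y=A_{Y\sm v}A_{Y\sm u}$. Otherwise we
can absorb the remaining factors into $A_{Y\sm u}$ and assume that $Y$ is irreducible. By Lemma
\ref{hom} we have $i(\theta(g)c_e,c_f)=0$. Lemmas \ref{lift} and \ref{planar} give
$\iota(g)\in A(Z\sm\widehat v)\,A(Z\sm\widehat u)$. Then $g\in A_{Y\sm v}A_{Y\sm u}$, by Lemma
\ref{fold}.

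Suppose now that $Y$ contains a pair $\varepsilon=\{s,t\}$ with label $\infty$, where
$s=s(\varepsilon)$. Set
\[ c=c_\varepsilon,\qquad Y_0=Y\sm\varepsilon,\qquad Y_1=Y\sm t,\qquad Y_2=Y\sm s,
\qquad y_1=T_c^Mx_\varepsilon,\qquad y_2=x_\varepsilon. \]
From now on we write $gy$ for $\varphi(g)y$.

For $w\neq s$, the class $\varphi(w)$ is a product of twists along curves disjoint from
$x_\varepsilon$. For $w\neq t$, the same is true of $T_c^{-M}\varphi(w)T_c^M$. Hence $A_{Y_j}$
fixes $y_j$, for $j=1,2$. Moreover each of the curves $c,c_e,c_f$ is fixed by $T_c$ and meets
$x_\varepsilon$ at most once, so it meets $y_j$ at most once. It follows from (a) that
\begin{equation}\label{near}
d_c(hp,y_j)\leq K \qquad\text{if } h\in A_{Y_j},\ p\in\{c,c_e,c_f\}
\text{ and } hp \text{ crosses } c.
\end{equation}
On the other hand $d_c(y_1,y_2)\geq M-K$, by (b).

The subgroups $A_{Y_1}$ and $A_{Y_2}$ generate $A_Y$. Choose $g$ in its double coset, and an
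expression $g=g_1\cdots g_k$ with each $g_j$ in $A_{Y_1}$ or $A_{Y_2}$, so that $k$ is minimal.
If $k\leq 1$ we conclude by the induction hypothesis for $Y_1$ or $Y_2$.

Assume that $k\geq 2$. By minimality the $g_j$ belong alternately to $A_{Y_1}$ and $A_{Y_2}$,
and
\[ g_j\notin A_{Y_0}\ \text{ for all } j,\qquad g_1\notin A_{Y\sm f}\,A_{Y_0},\qquad
g_k\notin A_{Y_0}\,A_{Y\sm e}. \]
The pair $\varepsilon$ has exactly one element in $Y_1$ and one in $Y_2$. So the induction
hypothesis for these two sets applies to $(\varepsilon,\varepsilon)$, $(\varepsilon,f)$ and
$(e,\varepsilon)$. It shows that each $g_jc$ crosses $c$, that $g_1c$ crosses $c_f$, and that
$g_kc_e$ crosses $c$. Thus consecutive terms cross in the sequence
\[ z_0=c_f,\qquad z_j=g_1\cdots g_j\,c \quad (0<j<k),\qquad z_k=g\,c_e. \]
For $0<j<k$ we have
\[ d_{z_j}(z_{j-1},z_{j+1})=d_c(g_j^{-1}p,\,g_{j+1}q), \]
where $p\in\{c,c_f\}$ and $q\in\{c,c_e\}$. By (\ref{near}), one of the curves $g_j^{-1}p$ and
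$g_{j+1}q$ is within distance $K$ of $y_1$, and the other is within distance $K$ of $y_2$.
Their distance is therefore at least $M-3K>2K$. By Lemma \ref{chain} the curve $gc_e$ crosses
$c_f$, contrary to our hypothesis.
\end{proof}

{\em End of the proof of Proposition \ref{emb}.}
Proposition \ref{key}, with $Y=S$, $e=\{u\}$ and $f=\{v\}$, gives one implication. Conversely,
let $g=g'g''$ with $g'\in A_{S\sm v}$ and $g''\in A_{S\sm u}$. By Lemma \ref{hom} we have
$i(\varphi(g)c_u,c_v)=i(c_u,c_v)=0$. The curves $c_u$ are non-separating, since $c_u$ meets
$x_{\{u\}}$ once. An element of the kernel of $\varphi$ lies in every $A_{S\sm u}$, and so is
trivial. Finally $\varphi(u)$ is a product of $N$ disjoint Dehn twists, and $N=1$ when all
labels lie in $\{2,3,\infty\}$. \qed

\end{document}
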